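# Subadditivity of Krengel entropy and the Pinsker algebra of infinite transformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Krengel entropy is subadditive under joins of σ-finite factors. It follows that every conservative, ergodic, measure preserving transformation with a zero entropy factor has a maximal one, with no assumption of quasi finiteness. This factor is generated by the strongly predictable sets. Its intersection with any other factor is σ-finite, and the two are relatively independent over that intersection. We also construct transformations with arbitrary Krengel entropy and zero Parry entropy, and show that the simple random walk on $\mathbb Z^2$ has no factor of finite entropy.

## §0 Introduction

Consider a conservative, ergodic, measure preserving transformation $(X,\mathcal B,m,T)$. A set $A$ of finite measure is *predictable* if $A\in\sigma(T^{-n}A:n\ge1)$.

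For finite $m$, the predictable sets form the largest factor of zero entropy (Pinsker [Pi]). For infinite $m$, factors are required to be σ-finite and entropy is that of Krengel [K1]. Predictable sets are then dense [K2], and there may be no zero entropy factor at all. The remaining problem is this:

- If $T$ has a zero entropy factor, does it have a maximal one?

The question is stated by Aaronson and Park [AP], and Roy [R] traces it back to [K1]. In [AP, Theorem 5.1] it is answered positively for *log lower bounded* transformations, those having a set whose return time has integrable logarithm. Janvresse, Meyerovitch, Roy and de la Rue [JMRR] extended this to *quasi finite* transformations, those having a set whose return time has finite entropy. They showed that for such transformations Krengel entropy equals the entropy of the Poisson suspension. For Poisson entropy there is a general Pinsker theory, including disjointness [JMRR], [R]. However, zero Krengel entropy does not imply zero Poisson entropy [JR], so that theory does not settle the question.

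Here we answer it positively for all transformations. After fixing notation in §1, we prove in §2 that
$$\underline h(T,\mathcal C\vee\mathcal D)\le \underline h(T,\mathcal C)+\underline h(T,\mathcal D)$$
for any two factors of a conservative transformation. The factors need not share a set of finite measure.

In §3 we obtain the maximal zero entropy factor $\Pi$ and describe it by a strong form of predictability. We then show that $\Pi$ meets every factor in a factor, over which the two are relatively independent. This gives analogues of Pinsker's disjointness theorem and of the Rokhlin–Sinai inclusion of $\Pi$ in the tail.

Ordinary predictability cannot describe $\Pi$ in general. In §4 we construct transformations of any prescribed Krengel entropy in which every set of finite positive measure is a strong generator. Their Parry entropy is zero. So Parry's and Krengel's entropies can differ, a question left open in [JMRR] and [JR].

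In §5 we characterize the quasi finite Markov shifts and settle the question on the planar random walk in [AP, §3, Remark 2].

## §1 Entropy

Throughout, $(X,\mathcal B,m)$ is a standard σ-finite measure space and $T$ is conservative and measure preserving. Invertibility and ergodicity are assumed only where stated. Relations between sets are mod $m$. Put
$$\mathcal F:=\{A\in\mathcal B:m(A)<\infty\},\qquad \mathcal F_+:=\{A\in\mathcal F:m(A)>0\}.$$

For a probability preserving $S$, the symbols $H(\alpha)$, $\alpha_0^{n-1}(S)$ and $h(S,\alpha)$ have their usual meanings. A countably valued function is identified with the partition it generates. Comparison with a geometric distribution gives, for $Z$ with values in $\{0,1,2,\dots\}$,
$$H(Z)\le 1+\log(1+EZ).\tag{1.1}$$

### Induced transformations

For $A\in\mathcal F_+$ let $\varphi_A(x):=\min\{n\ge1:T^nx\in A\}$, and let $T_A:=T^{\varphi_A}$ on $A$. We write $m_A$ for normalized measure on $A$, and $E_A$, $H_A$ for expectation and entropy under $m_A$.

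- $\rho_A$ is the partition of $A$ by $\varphi_A$, and $\rho_A^M$ is the finite partition by $\varphi_A\wedge M$.
- $A$ is *quasi finite* if $H_A(\rho_A)<\infty$.
- With $\tau_n:=\sum_{i<n}\varphi_A\circ T_A^i$, Kac's formula gives
$$\int_A\sum_{0\le t<\tau_n}g\circ T^t\,dm\le n\int_Xg\,dm\qquad(g\ge0).\tag{1.2}$$

### Krengel entropy

A *factor* is a σ-finite sub-σ-algebra $\mathcal C$ with $T^{-1}\mathcal C\subset\mathcal C$. It is *strict* if $T^{-1}\mathcal C=\mathcal C$. Its Krengel entropy is
$$\underline h(T,\mathcal C):=\sup_{A\in\mathcal C\cap\mathcal F_+}m(A)\,h(T_A,\mathcal C\cap A),$$
and $\underline h(T):=\underline h(T,\mathcal B)$.

By Abramov's formula ([Ab], [K1]), applied on the invariant set swept out by $A$, the quantity under the supremum increases with $A$ and is continuous along increasing sequences. Hence
$$\underline h(T,\mathcal C)=\lim_k m(A_k)\,h(T_{A_k},\mathcal C\cap A_k)\quad\text{whenever } A_k\in\mathcal C\cap\mathcal F_+,\ A_k\uparrow X.\tag{1.3}$$
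If $T$ is ergodic, all $A\in\mathcal C\cap\mathcal F_+$ give the same value.

If $(\mathcal C_\lambda)$ is an upward directed family of factors, then
$$\underline h\Big(T,\bigvee_\lambda\mathcal C_\lambda\Big)=\sup_\lambda\underline h(T,\mathcal C_\lambda).\tag{1.4}$$
To see this, take the sets $A_k$ in one fixed $\mathcal C_\lambda$ and approximate finite partitions of $A_k$.

The *Parry entropy* [Pa] of $T$ is $\sup H(\mathcal C\mid T^{-1}\mathcal C)$, taken over all factors $\mathcal C$. The *Poisson entropy* of $T$ is the entropy of its Poisson suspension.

## §2 Synchronization and subadditivity

To reconstruct a join of two factors, one must match the visits of an orbit to a set $A$ in the first with its visits to a set $B$ in the second. Return times may have infinite entropy, so the long ones cannot be recorded. Near a long return time we record instead the *number of visits* to $B$ between consecutive visits to $A$. This is always integrable.

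Fix $A,B\in\mathcal F_+$ and put
$$u(x):=\#\{0\le t<\varphi_A(x):T^tx\in B\}\qquad(x\in A).$$
By (1.2), $\int_Au\,dm\le m(B)$, so $H_A(u)<\infty$ by (1.1). The first lemma is a standard block coding estimate.

**Lemma 2.1.** *Let $\gamma$ be a finite partition of $B$. For $x\in A$, let $V_n(x)$ be the word listing, in order, the atoms $\gamma(T^tx)$ for those $0\le t<\tau_n(x)$ with $T^tx\in B$. Then*
$$\limsup_n\frac{m(A)}n\,H_A(V_n)\le m(B)\,h(T_B,\gamma).$$

*Proof.* The length of $V_n$ is $U_n:=\sum_{i<n}u\circ T_A^i$, and $H_A(U_n)=O(\log n)$ by (1.1).

Fix $k$. Let $p$ be the distribution under $m_B$ of the $(T_B,\gamma)$-name of length $k$. Let $I$ be the information function of $\gamma_0^{k-1}(T_B)$, extended by $0$ off $B$.

For $0\le r<k$, cut a word $v$ of length $N$ into an initial piece of length $r\wedge N$, consecutive blocks of length $k$, and a remainder of length less than $k$. Let $q_r(v)$ be the product of the $p$-probabilities of the blocks, multiplied by $(\#\gamma)^{-1}$ for each letter outside the blocks. For every $N$, $q_r$ is a probability on the words of length $N$. Therefore
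$$H_A(V_n\mid U_n)\le E_A\log\frac1{q_r(V_n)}.$$
Each position in $V_n$ begins a block for at most one $r$. Averaging over $r$ and using (1.2),
$$\begin{aligned}H_A(V_n\mid U_n)&\le 2k\log\#\gamma+\frac1kE_A\sum_{t<\tau_n}I\circ T^t\\&\le 2k\log\#\gamma+\frac{n\,m(B)}{k\,m(A)}H_B(\gamma_0^{k-1}(T_B)).\end{aligned}$$
Let $n\to\infty$ and then $k\to\infty$. ∎

**Lemma 2.2 (Synchronization).** *Let $\mathcal D$ be a factor and $B\in\mathcal D\cap\mathcal F_+$. Let $\beta\subset\mathcal D$ be a finite partition of $B$, and put $\eta:=\beta\cup\{B^c\}$. For every $A\in\mathcal F_+$ and $\epsilon>0$ there are $M\in\mathbb N$ and functions $W_n$ on $A$, each of finite entropy, such that:*

(a) $\displaystyle\limsup_n\frac{m(A)}nH_A(W_n)\le\underline h(T,\mathcal D)+\epsilon$;

(b) *for $0\le i<n$, the atom $\eta(T_A^ix)$ is a.e. a function of $W_n(x)$ and the numbers $(\varphi_A\wedge M)(T_A^jx)$, $i\le j<n$.*

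*Proof.*

¶1 *Definition of $W_n$.* For $x\in A$ let
$$\psi(x):=\inf\{t\ge1:T^tx\in A\cap B\}\in\mathbb N\cup\{\infty\}.$$
Put $\chi_M:=(u,1_B)$ on $[M\le\psi<\infty]$, and $\chi_M:=*$ on the rest of $A$. The function $(u,1_B)$ has finite entropy, and the sets $[M\le\psi<\infty]$ decrease to the empty set. So $H_A(\chi_M)\to0$ by dominated convergence. Fix $M$ with $m(A)H_A(\chi_M)<\epsilon$.

Let $V_n$ be the word of Lemma 2.1 for $\gamma:=\beta\vee\rho_B^M\subset\mathcal D$. Write $x_i:=T_A^ix$, and let $W_n(x)$ consist of:

- the word $V_n(x)$ and the bit $1_{[\psi=\infty]}(x)$;
- the values $\chi_M(x_i)$ for $0\le i<n$;
- the values $(u(x_i),1_B(x_i))$ for $\max(0,n-M)\le i<n$.

Then $H_A(W_n)\le H_A(V_n)+nH_A(\chi_M)+O(1)$, and (a) follows from Lemma 2.1.

¶2 *Decoding.* By conservativity, for a.e. $x$ with $\psi(x)=\infty$ no $x_i$ lies in $B$, and (b) holds. For a.e. other $x$, all the $\psi(x_i)$ are finite.

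For such $x$ we show, by downward induction on $i$, that $(u(x_i),1_B(x_i))$ is determined by the data in (b). If $i\ge n-M$ or $\chi_M(x_i)\ne*$, this pair is part of $W_n(x)$.

Otherwise $t:=\psi(x_i)<M$. Then $T^tx_i=x_\ell$, where $\ell$ is the least index greater than $i$ with $x_\ell\in B$. Since $\ell\le i+t<n$, the inductive hypothesis determines $\ell$. The return times $\varphi_A(x_j)$, $i\le j<\ell$, are less than $M$, so they are known, and so is their sum $t$.

The letter of $V_n(x)$ belonging to $x_\ell$ is in position $\sum_{j=\ell}^{n-1}u(x_j)$ counted from the end. This position is known. Read the word backwards, starting from the preceding letter, and let $g_1,g_2,\dots$ be the values of $\varphi_B\wedge M$ found there. Because $t<M$, the times $s\in[0,t)$ with $T^sx_i\in B$ are exactly the nonnegative numbers among
$$t-g_1,\quad t-g_1-g_2,\quad\dots$$
These times, together with $\varphi_A(x_i)$, determine $u(x_i)$ and $1_B(x_i)$. This completes the induction.

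Finally, if $x_i\in B$, its $\beta$-atom is read from the letter in position $\sum_{j=i}^{n-1}u(x_j)$ from the end. ∎

**Theorem 2.3.** *For any factors $\mathcal C,\mathcal D$ of a conservative measure preserving transformation,*
$$\underline h(T,\mathcal C\vee\mathcal D)\le\underline h(T,\mathcal C)+\underline h(T,\mathcal D).$$

*Proof.* Let $A\in\mathcal C\cap\mathcal F_+$ and let $\alpha\subset\mathcal C$ be a finite partition of $A$. Take $\eta,\epsilon,M,W_n$ as in Lemma 2.2.

By (b), the $T_A$-name of length $n$ for $\alpha\vee(\eta\cap A)$ is determined by $W_n$ and the corresponding name for $\alpha\vee\rho_A^M$. The latter partition is finite and $\mathcal C$-measurable. So by (a),
$$m(A)\,h(T_A,\alpha\vee(\eta\cap A))\le\underline h(T,\mathcal C)+\underline h(T,\mathcal D)+\epsilon .$$
The partitions $\alpha\vee(\eta\cap A)$ form a directed family. They generate $(\mathcal C\vee\mathcal D)\cap A$, because $\mathcal D$ is σ-finite. Hence
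$$m(A)\,h(T_A,(\mathcal C\vee\mathcal D)\cap A)\le\underline h(T,\mathcal C)+\underline h(T,\mathcal D).$$
Now let $A\uparrow X$ within $\mathcal C$ and apply (1.3). ∎

**Remark.** It is essential that both algebras be σ-finite. Danilenko and Rudolph [DR] construct an infinite measure preserving $T$ and a probability preserving $S$, both of zero entropy, with $\underline h(T\times S)=\infty$.

## §3 Pinsker algebra

In this section $T$ is conservative and ergodic. Call $A\in\mathcal F_+$ *strongly predictable* if
$$\rho_A^M\subset\sigma(T_A^{-k}\rho_A^M:k\ge1)\qquad\text{for every }M,$$
or equivalently if $h(T_A,\rho_A^M)=0$ for every $M$. Thus each truncated return time must be predictable from the return times truncated at the same level.

Let $\mathcal F_\Pi$ consist of the strongly predictable sets and the null sets. For $F\in\mathcal F_+$, let $\mathcal P_F$ be the Pinsker algebra of the probability preserving transformation $T_F$.

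**Theorem 3.1.**

(i) *$T$ has a zero entropy factor if and only if $\mathcal F_\Pi\cap\mathcal F_+\neq\emptyset$. In that case $\Pi:=\sigma(\mathcal F_\Pi)$ is a strict factor of zero entropy, it contains every zero entropy factor, and $\Pi\cap\mathcal F=\mathcal F_\Pi$.*

(ii) *$\mathcal F_\Pi$ is a ring of predictable sets, and $\{A\in\mathcal F_\Pi:A\subset F\}=\mathcal P_F$ for every $F\in\mathcal F_\Pi\cap\mathcal F_+$.*

*Proof.*

¶1 For $A\in\mathcal F_+$, the algebra $\mathcal B_A:=\sigma(T^{-n}A:n\ge0)$ is the smallest factor containing $A$. Its trace on $A$ is generated by the functions $\varphi_A\circ T_A^k$, $k\ge0$. Hence
$$\underline h(T,\mathcal B_A)=m(A)\sup_Mh(T_A,\rho_A^M).$$
So $A\in\mathcal F_\Pi$ if and only if $A$ belongs to some zero entropy factor.

¶2 Suppose there is a zero entropy factor. By Theorem 2.3 the zero entropy factors form a directed family, and by (1.4) their join has zero entropy. By ¶1, the sets of finite measure in this join are exactly those in $\mathcal F_\Pi$. The join is σ-finite, so it equals $\Pi$. In particular $\mathcal F_\Pi$ is a ring. If there is no zero entropy factor, $\mathcal F_\Pi$ is the ring of null sets.

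¶3 *Every zero entropy factor $\mathcal C$ is strict.* Let $A\in T^{-1}\mathcal C\cap\mathcal F_+$. Since $h(T_A,\mathcal C\cap A)=0$, every set in $\mathcal C\cap A$ has the form $T_A^{-1}G$ with $G\in\mathcal C\cap A$. Now
$$T_A^{-1}G=A\cap\bigcup_{n\ge1}\Big(T^{-n}G\setminus\bigcup_{0<j<n}T^{-j}A\Big)\in T^{-1}\mathcal C.$$
Letting $A\uparrow X$ gives $\mathcal C=T^{-1}\mathcal C$. Applied to $\Pi$, this finishes the proof of (i). Applied to $\mathcal B_A$, it shows that every strongly predictable set $A$ is predictable.

¶4 Let $F\in\mathcal F_\Pi\cap\mathcal F_+$. As $h(T_F,\Pi\cap F)=0$, we have $\Pi\cap F\subset\mathcal P_F$. In particular $\varphi_F$ is $\mathcal P_F$-measurable. So the factor
$$\sigma(T^{-n}G:G\in\mathcal P_F,\ n\ge0)$$
has trace $\mathcal P_F$ on $F$. It therefore has zero entropy, and $\mathcal P_F\subset\Pi$. ∎

**Remark.** A quasi finite set $A$ is predictable if and only if $h(T_A,\rho_A)=0$ [K1, Proposition 7.1]. For such sets, predictability and strong predictability therefore agree. The ring used in [AP, Theorem 5.1] consists of those $A\in\mathcal F_\Pi$ with $\int_A\log\varphi_A\,dm<\infty$.

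### Relative independence

In infinite measure, two factors can intersect trivially. The next theorem shows that this never happens when one of them is $\Pi$.

Its first step adapts the infinite relative product argument of Lemańczyk, Parreau and Thouvenot ([LPT], see also [LRR]). Its second step is in the spirit of Rokhlin and Sinai [RS], with Lemma 2.2 in place of a finite entropy assumption.

**Theorem 3.2.** *Suppose that $T$ has a zero entropy factor, and let $\mathcal C$ be any factor. Then $\mathcal C\cap\Pi$ is σ-finite, it is the maximal zero entropy factor contained in $\mathcal C$, and*
$$E(f\mid\mathcal C)=E(f\mid\mathcal C\cap\Pi)\qquad\text{for all } f\in L^1(\Pi).$$

*Proof.* It suffices to prove the following claim:
$$g:=E(1_B\mid\mathcal C)\ \text{ is $\Pi$-measurable for every }B\in\Pi\cap\mathcal F_+ .\tag{3.1}$$
Indeed $\int g\,dm=m(B)$, so some set $[g>c]$ with $c>0$ lies in $\mathcal C\cap\Pi\cap\mathcal F_+$. Its preimages cover $X$, so $\mathcal C\cap\Pi$ is σ-finite. The other assertions then follow from (3.1) and Theorem 3.1.

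¶1 *Proof of (3.1) for $T$ invertible and $\mathcal C$ strict.* Let $\pi:X\to Y$ be the factor map defining $\mathcal C$. Disintegrate $m=\int m_y\,dm_Y(y)$. The $m_y$ are probabilities, since $\mathcal C$ is σ-finite. On $X^{\mathbb N}$ put
$$\tilde m:=\int m_y^{\otimes\mathbb N}\,dm_Y(y),\qquad\tilde T:=T\times T\times\cdots .$$
Then $\tilde T$ preserves $\tilde m$, and each coordinate projection $p_i$ is a factor map onto $(X,m,T)$. Almost every orbit visits the finite measure set $p_1^{-1}B$ infinitely often, so $\tilde T$ is conservative by Maharam's recurrence theorem [A, §1.1].

The transformation $\tilde T$ need not be ergodic, but Theorem 2.3 and (1.4) do not require this. They show that $\tilde\Pi:=\bigvee_ip_i^{-1}\Pi$ has zero entropy. By the strong law of large numbers in each fibre,
$$g\circ p_1=\lim_n\frac1n\sum_{i=1}^n1_B\circ p_i\qquad\tilde m\text{-a.e.}$$
So for $c>0$, the finite measure set $G:=[g>c]$ satisfies $p_1^{-1}G\in\tilde\Pi$. If $G$ is not null, its return time process has the same law as that of $p_1^{-1}G$. Hence $G\in\mathcal F_\Pi$, which proves (3.1) in this case.

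¶2 *For $T$ invertible and any factor $\mathcal C$,*
$$E(1_B\mid\mathcal C)=E\Big(1_B\Bigm|\bigvee_{k\ge0}T^k\mathcal C\Big)\qquad(B\in\Pi\cap\mathcal F_+).\tag{3.2}$$

Fix $A\in\mathcal C\cap\mathcal F_+$. Put
$$\mathcal G_i:=T_A^{-i}(\mathcal C\cap A),\qquad \zeta_i:=1_B\circ T_A^i.$$
The algebras $\mathcal G_i$ decrease with $i$. Apply Lemma 2.2 with $\mathcal D=\Pi$ and $\beta=\{B\}$. By (b), $\zeta_i$ is measurable with respect to $\sigma(W_n)\vee\mathcal G_i$ for $0\le i<n$.

For $1\le i<n$ and $\mathcal G\in\{\mathcal G_i,\mathcal G_{i-1}\}$, we therefore have
$$H_A(W_n\mid\mathcal G)=H_A(\zeta_i\mid\mathcal G)+H_A(W_n\mid\zeta_i\vee\mathcal G).$$
Subtracting these two identities and using stationarity,
$$\delta:=H_A(\zeta_0\mid\mathcal G_0)-H_A(\zeta_0\mid\mathcal G_{-1})\le H_A(W_n\mid\mathcal G_i)-H_A(W_n\mid\mathcal G_{i-1}).$$
Summing over $i$ gives $(n-1)\delta\le H_A(W_n)$. By (a), $m(A)\delta\le\epsilon$, and so $\delta=0$. By strict concavity of entropy,
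$$E_A(1_B\mid\mathcal G_{-1})=E_A(1_B\mid\mathcal G_0).$$

Next, $\mathcal G_0\subset(T\mathcal C)\cap A\subset\mathcal G_{-1}$. The second inclusion holds because, for $C\in\mathcal C$,
$$TC\cap A=T_A\{x\in A:T^{\varphi_A(x)-1}x\in C\}.$$
Hence $E(1_B\mid T\mathcal C)=E(1_B\mid\mathcal C)$ on $A$. As $A$ was arbitrary, this holds on $X$.

Applying it to $T^{-k}B$ gives $E(1_B\mid T^{k+1}\mathcal C)=E(1_B\mid T^k\mathcal C)$ for all $k\ge0$. Now (3.2) follows by martingale convergence. Since $\bigvee_kT^k\mathcal C$ is strict, ¶1 gives (3.1) for all factors of an invertible $T$.

¶3 If $T$ is not invertible, pass to its natural extension, which is conservative and ergodic [A, §3.1]. Factors of $T$ are factors of the extension, with the same entropy. By ¶2, each non-null set $[g>c]$ with $c>0$ is strongly predictable in the extension. It belongs to $\mathcal C$ and has the same return time process under $T$, so it lies in $\mathcal F_\Pi$. ∎

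**Corollary 3.3 (Disjointness).** *Suppose $T$ and $T'$ have a common conservative, ergodic extension. If $T'$ has a zero entropy factor, so does $T$. In particular, $T$ has no zero entropy factor if and only if it has no such common extension with a zero entropy transformation.*

*Proof.* Apply Theorem 3.2 in the extension, with $\mathcal C$ the factor defining $T$. For the last assertion, note also that $T$ is a common extension of itself and any of its factors. ∎

**Corollary 3.4 (Tails).** *Let $T$ be invertible, and let $\mathcal C$ be a factor with $\bigvee_kT^k\mathcal C=\mathcal B$. Then every zero entropy factor is contained in $\bigcap_nT^{-n}\mathcal C$. In particular, the natural extension of an exact, conservative, infinite measure preserving transformation has no zero entropy factor.*

*Proof.* By (3.2), $\Pi\subset\mathcal C$. Since $\Pi$ is strict, $\Pi\subset T^{-n}\mathcal C$ for all $n$. ∎

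For the next corollary, let $T$ be invertible with $m(X)=\infty$. We use two results of [JMRR].

- If some strict factor has zero Poisson entropy, then there is a maximal such factor $\Pi_{\rm Po}$.
- For a strict factor $\mathcal C_0$ and $A\in\mathcal C_0\cap\mathcal F_+$, the entropy of the Poisson suspension of $T$ relative to that of $\mathcal C_0$ equals $m(A)\,h(T_A\mid\mathcal C_0\cap A)$ [JMRR, Proposition 7.1].

**Corollary 3.5.** *If $\Pi$ and $\Pi_{\rm Po}$ both exist, they are equal, and the Krengel and Poisson entropies of $T$ coincide.*

*Proof.* By Theorem 3.2, $\mathcal C_0:=\Pi\cap\Pi_{\rm Po}$ is a strict factor. Both entropies vanish on it. By the second result quoted, the two entropies agree on every strict factor containing $\mathcal C_0$. Apply this to $\Pi$, $\Pi_{\rm Po}$ and $\mathcal B$. ∎

## §4 Transformations with every set predictable

A set $A$ is a *strong generator* if $\sigma(T^{-n}A:n\ge1)=\mathcal B$. Krengel [K2] showed that strong generators are dense in $\mathcal F$. We show that all sets of $\mathcal F_+$ can be strong generators, whatever the entropy.

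As in [JR], the example is a tower with very long return times arranged along an odometer. Here the return times encode the orbit of a second transformation.

**Theorem 4.1.** *For each $h_0\in[0,\infty]$ there is an invertible, conservative, ergodic, infinite measure preserving $T$ with $\underline h(T)=h_0$, for which every $A\in\mathcal F_+$ is a strong generator.*

*The only factor of such a $T$ is $\mathcal B$, and its Parry entropy is zero. If $h_0>0$, then every set of finite measure is predictable, but no set of positive measure is strongly predictable.*

### Construction

Let $(Y,\nu,R)$ be an invertible, weakly mixing, probability preserving transformation of entropy $h_0$. Let $\mathbb Z_2$ be the 2-adic integers with Haar measure, and put
$$S(z,y):=(z+1,Ry)\quad\text{on}\quad\Omega:=(\mathbb Z_2\setminus\mathbb Z)\times Y .$$
Then $S$ is ergodic and has entropy $h_0$. For $z=\sum_kz_k2^k$, let $\kappa(z):=\min\{k:z_k=0\}$.

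Choose increasing finite Borel partitions $\alpha_k$ of $Y$ which separate points. Let $c_k:Y\to\{1,\dots,q_k\}$ number the atoms of $\bigvee_{i=0}^{2^k}R^i\alpha_k$. Define
$$\ell_0:=0,\qquad L_k:=3\ell_k+1,\qquad\ell_{k+1}:=2\ell_k+q_kL_k,$$
$$\varphi(z,y):=L_{\kappa(z)}\,c_{\kappa(z)}(y).$$

Let $T$ be the tower over $S$ with height $\varphi$, on $X=\{(\omega,j):0\le j<\varphi(\omega)\}$, with base of measure one. It is invertible, conservative and ergodic, and $\underline h(T)=h_0$. Since $L_k\ge3^k$ and $[\kappa=k]$ has measure $2^{-k-1}$, we have $m(X)=\infty$.

*Proof of Theorem 4.1.* Write $\varphi_n:=\sum_{i<n}\varphi\circ S^i$, and put
$$J_{k,a}:=[aL_k,\ aL_k+2\ell_k]\qquad(k\ge0,\ 1\le a\le q_k).$$
By the choice of $L_k$, the interval $J_{k,a}$ is at distance greater than $\ell_k$ from every other interval in this family.

¶1 *Let $\omega=(z,y)$ and $k=\max_{0\le i<n}\kappa(z+i)$. The maximum is attained at a unique $i$, and $\varphi_n(\omega)\in J_{k,a}$ with $a=c_k(R^iy)$.*

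Between two indices with $\kappa=k$ there is one with $\kappa>k$, which gives uniqueness. By induction on $k$, the indices before $i$ contribute at most $\ell_k$ to $\varphi_n(\omega)$, and so do those after $i$. This proves the claim. It also gives $\varphi_n(\omega)\le\ell_{k+1}$, which continues the induction.

¶2 Fix a Borel set $A\in\mathcal F_+$. For $x=(z,y,j)$ put
$$N_x(t):=\#\{1\le s\le t:T^sx\in A\},\qquad t_x(n):=\varphi_n(z,y)-j.$$
Thus $t_x(n)$ is the time of the $n$-th visit to the base. By Hopf's ratio ergodic theorem there is a conull Borel set $X_0$ on which
$$N_x(t_x(n))\sim n\,m(A),\qquad N_x(t)=o(t).\tag{4.1}$$
We show that $x\mapsto N_x$ is injective on $X_0$. Suppose that $x=(z,y,j)$ and $x'=(z',y',j')$ lie in $X_0$ and that $N_x=N_{x'}$.

¶3 Let $r_k(z):=\sum_{i<k}(1-z_i)2^i$. Then $r_k(z)<2^k$ and $r_k(z)\to\infty$. The first two indices $i\ge0$ with $\kappa(z+i)\ge k$ are $r_k(z)$ and $r_k(z)+2^k$. Moreover $\kappa(z+r_k(z))=k$ if and only if $z_k=0$.

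Take $k$ large with $z_k=0$, and put $r:=r_k(z)$ and $a:=c_k(R^ry)$. By ¶1, both $\varphi_{r+1}(z,y)$ and $\varphi_{2r}(z,y)$ lie in $J_{k,a}$.

Let $n:=\lfloor3r/2\rfloor$. For large $k$, (4.1) and the equality $N_x=N_{x'}$ force
$$t_x(r+1)<t_{x'}(n)<t_x(2r).$$
So $\varphi_n(z',y')$ is within $|j-j'|$ of $J_{k,a}$. Once $\ell_k\ge|j-j'|$, it must lie in $J_{k,a}$, by ¶1 and the separation of the intervals. By ¶1 again,
$$z'_k=0\qquad\text{and}\qquad c_k(R^{r_k(z')}y')=c_k(R^{r_k(z)}y).\tag{4.2}$$

¶4 By symmetry, $z_k=z_k'$ for all large $k$. Hence $d:=z'-z$ is an integer, and $r_k(z')=r_k(z)-d$ for large $k$. By (4.2) and the definition of $c_k$, the points $y$ and $R^{-d}y'$ lie in the same atom of $\alpha_k$ for infinitely many $k$. So $(z',y')=S^d(z,y)$, and $x'=T^ex$ for some $e\in\mathbb Z$.

If $e\ne0$, the sequence $(1_A(T^sx))_{s\ge1}$ is eventually periodic. This contradicts (4.1), which says that it has infinitely many ones and density zero. Thus $x=x'$.

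¶5 The Borel map $x\mapsto(1_A(T^sx))_{s\ge1}$ is therefore injective on $X_0$. By the Lusin–Souslin theorem, $A$ is a strong generator.

Any factor $\mathcal C$ contains some $A\in\mathcal F_+$, so $T^{-1}\mathcal C=\mathcal C=\mathcal B$. Hence the Parry entropy is zero. For $h_0>0$ there is no zero entropy factor, and the last assertion follows from Theorem 3.1. ∎

**Remark.** We do not determine the Poisson entropy of these examples. The question in [JR] of whether Poisson entropy always dominates Krengel entropy is not settled here.

## §5 Quasifiniteness of Markov shifts

**Theorem 5.1.** *Let $T$ be conservative and ergodic. Suppose that $m(\Omega)=1$ and that the return times $X_i:=\varphi_\Omega\circ T_\Omega^i$, $i\ge0$, are independent with common law $f=(f_n)$. The following are equivalent:*

(a) $\sum_nf_n\log(1/f_n)<\infty$;

(b) *$T$ is quasi finite;*

(c) *$T$ has a factor of finite Krengel entropy.*

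This applies to the Markov shift of any irreducible recurrent chain, with $\Omega$ the set where the chain is at a given state at time zero.

*Proof.* Condition (a) says that $\Omega$ is quasi finite, so it implies (b). If $A$ is quasi finite, then $\underline h(T,\mathcal B_A)\le m(A)H_A(\rho_A)$, so (b) implies (c).

Now let $\mathcal C$ be a factor of finite entropy. Choose $A\in\mathcal C\cap\mathcal F_+$ such that $G:=A\cap\Omega$ has positive measure.

¶1 *$\sup_Mh(T_G,\rho_G^M)<\infty$.*

Apply Lemma 2.1 with $(G,A)$ in place of $(A,B)$ and with $\gamma:=\rho_A^M\vee\{G,A\setminus G\}$. The word $V_n$ determines the first $n$ values of $\varphi_G\wedge M$ along the $T_G$-orbit. Hence
$$m(G)\,h(T_G,\rho_G^M)\le m(A)\,h(T_A,\gamma)\le\underline h(T,\mathcal C)+m(A)\log2 .$$

¶2 Let $\psi$ be the return time to $G$ under $T_\Omega$. It is integrable on $G$, and $\varphi_G=X_0+\dots+X_{\psi-1}$. Put
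$$\iota(n):=\lfloor\log(1/f_n)\rfloor,\qquad J:=\max_{i<\psi}\iota(X_i),\qquad J_M:=J\,1_{[\varphi_G<M]} .$$
Each $J_M$ is bounded. *We claim that $J$ is integrable on $G$.*

For any $\ell,s,j$,
$$m_\Omega\Big(X_0+\dots+X_{\ell-1}=s,\ \max_{i<\ell}\iota(X_i)\ge j\Big)\le\ell e^{-j}.\tag{5.1}$$
To see this, choose the index $i$ with $\iota(X_i)\ge j$ and condition on the other variables. The sum then prescribes the value of $X_i$, and that value has probability at most $e^{-j}$.

Let $\theta$ be the partition of $G$ by $(\psi,\varphi_G\wedge M,J_M)$. It has finite entropy. Consider an atom of $\theta_0^{n-1}(T_G)$ with name $(\ell_k,s_k,j_k)_{k<n}$. The numbers $\ell_k$ specify disjoint blocks of the sequence $(X_i)$. Apply (5.1) to the blocks with $s_k<M$, and note that $j_k=0$ for the others. By independence, the atom has $m$-measure at most $\prod_k\ell_ke^{-j_k}$. It follows that
$$h(T_G,\theta)\ge E_GJ_M-E_G\log\psi .$$
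On the other hand, by (1.1),
$$h(T_G,\theta)\le h(T_G,\rho_G^M)+H_G(\psi)+1+\log(1+E_GJ_M).$$
With ¶1, these two bounds show that $E_GJ_M$ is bounded in $M$. The claim follows by monotone convergence.

¶3 By ¶2, $J\circ T_G^k/k\to0$ a.e. on $G$. The index $i$ belongs to the $k$-th excursion from $G$ for some $k\le i$, and $k\to\infty$ as $i\to\infty$. So $\iota(X_i)/i\to0$ a.e. on $G$.

The variables $\iota(X_i)$ are independent and identically distributed, and $m(G)>0$. By the second Borel–Cantelli lemma they are integrable, which is (a). ∎

**Corollary 5.2.** *Every factor of the simple random walk on $\mathbb Z^2$ has infinite Krengel entropy. In particular, this walk is not quasi finite.*

*Proof.* Let $f$ be the law of the first return time to the origin. The probability of being at the origin at time $n$ is at most $C/n$, so $f_n\le C/n$. Also $\sum_{k>n}f_k\sim\pi/\log n$ [DE], so $\sum_nf_n\log n=\infty$. Therefore
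$$\sum_nf_n\log\frac1{f_n}\ge\sum_nf_n\log\frac nC=\infty,$$
and Theorem 5.1 applies. ∎
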